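\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\An}{\mathbb{A}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Hb}{\mathsf{H}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\inte}{int}

\title[Simplicial volume and quasi-isometries]{Vanishing of the simplicial volume is not a quasi-isometry invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct, in every dimension at least $15$, two closed aspherical manifolds with bi-Lipschitz homeomorphic universal coverings, exactly one of which has zero simplicial volume. The main tool is a finite \emph{smearing complex}, which identifies bounded cohomology classes while preserving asphericity.
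\end{abstract}

\maketitle

\section{Introduction and outline of the paper}

Gromov's simplicial volume $\|M\|$ of a closed oriented manifold $M$ measures how many simplices, counted with real weights, are needed to represent the fundamental class~\cite{G} (see Section~\ref{s:basic}). It is a homotopy invariant, so for aspherical $M$ it depends only on $\pi_1(M)$. Many results show that it is governed by the geometry of the universal covering. The sharpest one is the \emph{Proportionality Principle}:

\begin{theorem}[\cite{G,T}]
If two closed oriented Riemannian manifolds $M_0$ and $M_1$ have isometric universal coverings, then
$$\|M_0\|/\operatorname{Vol}M_0=\|M_1\|/\operatorname{Vol}M_1 .$$
\end{theorem}

Thurston's proof, completed by L\"oh~\cite{L}, averages or \emph{smears} a cycle over the isometry group of the covering. In particular, the isometry type of $\wt M$ decides whether $\|M\|$ vanishes. This raises the question whether large-scale geometry is enough: \emph{for closed aspherical manifolds, is the vanishing of the simplicial volume a quasi-isometry invariant of the fundamental group?}

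There is a good deal of evidence for a positive answer. The simplicial volume vanishes if $\pi_1(M)$ is amenable~\cite{G}, and it is positive if $M$ is aspherical of dimension at least two and $\pi_1(M)$ is hyperbolic~\cite{Mi}. Both hypotheses are invariant under quasi-isometry. In dimension three, positivity detects the hyperbolic pieces of the geometric decomposition~\cite{So}, and these are preserved by quasi-isometries~\cite{KL}. Bader, Furman and Sauer~\cite{BFS} extended proportionality to aspherical manifolds whose fundamental groups are hyperbolic and integrably measure equivalent. Finally, the $L^2$-Betti numbers obey the same Proportionality Principle, and their vanishing is a quasi-isometry invariant~\cite[Section 8]{G2}.

As far as we know, the question has been open in every dimension greater than three. We show that the answer is negative, even for bi-Lipschitz homeomorphisms.

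\begin{theorem}[Main theorem]\label{main}
For every $n\ge15$ there are closed, connected, oriented, aspherical Riemannian $n$-manifolds $M_0$ and $M_1$ whose universal coverings are bi-Lipschitz homeomorphic, and such that
$$\|M_0\|=0,\qquad \|M_1\|>0 .$$
In particular, $\pi_1(M_0)$ and $\pi_1(M_1)$ are quasi-isometric.
\end{theorem}

Both manifolds are assembled from copies of one piece. A \textbf{signed surface} is a compact connected oriented surface $\Sigma$ with nonempty boundary, other than the disc, together with a parametrization of each boundary component by $S^1=\R/\Z$. The sign $\eps_i=\pm1$ of the $i$th component records whether its parametrization agrees with the boundary orientation. If $W$ is an oriented manifold with $\partial W=Z\times S^1$, we denote by $M(\Sigma)$ the closed manifold obtained from $Z\times\Sigma$ by attaching one copy of $W$ for each component of $\partial\Sigma$. We orient it so that the $i$th copy has $\eps_i$ times the orientation of $W$.

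\begin{theorem}\label{signs}
For every $n\ge15$ there is a compact connected oriented PL $n$-manifold $W$ with $\partial W=Z\times S^1$ such that $W$ and the components of $\partial W$ are aspherical, the latter are $\pi_1$-injective, and the following holds. For every signed surface $\Sigma$, the manifold $M(\Sigma)$ is aspherical and smoothable, and
$$\|M(\Sigma)\|=0\quad\Longleftrightarrow\quad\sum_i\eps_i=0 .$$
\end{theorem}

Thus the contributions of oppositely oriented pieces cancel. For example, the double of $W$ has zero simplicial volume, whereas the double twisted by a reflection of $S^1$ does not. On the other hand, the large-scale geometry of $M(\Sigma)$ need not remember how often each sign occurs. This flexibility of surfaces with coloured boundary was discovered by Behrstock and Neumann~\cite{BN}.

Section~\ref{s:basic} explains the strategy. The smearing complex is built in Section~\ref{s:smear}, and the manifold $W$ in Section~\ref{s:W}. Theorems~\ref{signs} and~\ref{main} are proved in Sections~\ref{s:vol} and~\ref{s:bilip}. Our construction says nothing about dimensions $4$ to $14$.

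\section{Basic definitions and strategy of the proof}\label{s:basic}

All (co)homology has real coefficients. The \textbf{simplicial volume} of a closed oriented $n$-manifold $M$ is the infimum of $\sum|a_k|$ over the singular cycles $\sum a_k\sigma_k$ representing $[M]$. We write $H_b^*$ for bounded cohomology. It depends only on the fundamental group, and $\|M\|=0$ if and only if every class in $H_b^n(M)$ vanishes on $[M]$~\cite{G,I}. Products of closed hyperbolic manifolds have positive simplicial volume, and so does any manifold that maps to one of them with nonzero degree~\cite{G}.

For disconnected spaces, asphericity and $\pi_1$-injectivity are understood componentwise. A subspace is \textbf{incompressible} if it is aspherical and $\pi_1$-injective. We often use Whitehead's theorem: a graph of aspherical spaces with $\pi_1$-injective edge maps is aspherical, and its vertex and edge spaces are incompressible.

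We need two further results. The first is a recent theorem of Monod and Zhou.

\begin{theorem}[\cite{MZ}, Theorem D]\label{MZ}
Every epimorphism of groups $G\to H$ induces an injection $H_b^k(H)\to H_b^k(G)$ in every degree $k$.
\end{theorem}

\begin{proof}
We recall their argument. Let $\cM_h$ be the set of means on the fibre over $h\in H$. The convolution $(m*m')(u)=\iint u(gg')\,dm'(g')\,dm(g)$ is associative, affine in each variable, and weak-$*$ continuous in $m$. Let $I$ be a minimal nonempty closed convex left ideal of $\cM_1$. For $e'\in I$, the set $\{e\in I: e*e'=e\}$ is a closed convex left ideal. It is nonempty by the Markov--Kakutani theorem, so it equals $I$. Hence $e*\cM_1*e=\{e\}$ for a fixed $e\in I$. Any element of $e*\cM_h*e$ is then a two-sided inverse, with unit $e$, of any element of $e*\cM_{h^{-1}}*e$. So $e*\cM_h*e$ consists of a single mean $s(h)$, and $s(h)*s(h')=s(hh')$. Integrating a bounded inhomogeneous cochain against $s(h_k),\dots,s(h_1)$ in turn defines a chain map which is left inverse to the pullback.
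\end{proof}

\begin{theorem}[\cite{Sa}]\label{Sapir}
A finitely generated group with a recursive presentation whose presentation complex is aspherical embeds in the fundamental group of a finite aspherical $2$-complex.
\end{theorem}

\subsection*{Strategy of the proof}
We start from a \emph{core} $C$, the product of a closed hyperbolic manifold and five one-holed tori. The manifold $W$ will contain finitely many copies of $C$, and the rest of $W$ will be filled by tori of positive dimension. A bounded class therefore evaluates on $[M(\Sigma)]$ as a signed sum over the cores.

To make this sum cancel, we must force every bounded class to have the same restriction to corresponding cores in different copies of $W$. By Theorem~\ref{MZ}, it is enough to compare the restrictions to roses $R_0\subset C$ that generate $\pi_1(C)$. We join $R_0$ to a second rose $R_1\subset Z$, which is shared by all copies of $W$. A homotopy between the two roses would destroy the incompressibility that we need. The following complex acts like a homotopy on bounded cohomology, and yet leaves $R_1$ incompressible.

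\begin{theorem}\label{smear}
Let $R$ be a finite rose with at least two petals. There are a finite connected $2$-complex $X$, embeddings $i_0,i_1\colon R\to X$ onto disjoint subcomplexes $R_0,R_1$, and a map $\rho\colon X\to R$ with $\rho i_0=\rho i_1=\id$, such that:
\begin{enumerate}
\item $i_0^*=i_1^*\colon H_b^k(X)\to H_b^k(R)$ for every $k$;
\item if $C$ is a connected aspherical complex containing $R_0$, then $C\cup_{R_0}X$ is aspherical, and $R_1$ is incompressible in it.
\end{enumerate}
\end{theorem}

In (2) the rose $R_0$ is not required to be $\pi_1$-injective in $C$. We will attach $X$ to the core, thicken it using tori, and close it up by a version of Davis' reflection trick~\cite{D} that respects these tori.

\section{The smearing complex}\label{s:smear}

\subsection*{Small cancellation}
The next lemma is a relative form of asphericity in Gromov's graphical small cancellation theory~\cite{G3,O}.

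\begin{lem}\label{sc}
Let $L\ge1$, and let $Y_1,\dots,Y_m$ be connected subgraphs of a connected graph $\Lambda$. Suppose that each has girth at least $6L$, and that any two have at most $L$ edges in common. Let $E_i$ be an aspherical complex with $1$-skeleton $Y_i$. Then $E=\Lambda\cup E_1\cup\dots\cup E_m$ is aspherical, and every $E_i$ is incompressible in $E$.
\end{lem}

\begin{proof}
It suffices to prove that $\pi_2(E,E_i)=0$ for all $i$. Indeed, this gives $\pi_1$-injectivity and $\pi_2(E)=0$. In degrees at least two, the cellular chain complex of $\wt E$ is then the direct sum of those of the contractible lifts of the $E_i$, so $H_k(\wt E)=0$ for $k\ge3$.

An element of $\pi_2(E,E_i)$ is represented by a \emph{picture}. This consists of disjoint discs $\Delta_0,\dots,\Delta_h\subset S^2$, indices $i(j)$ with $i(0)=i$, and a map $\varphi\colon S^2\setminus\inte\Delta_0\to E$ which sends $\partial\Delta_j$ into $Y_{i(j)}$, sends $\Delta_j$ into $E_{i(j)}$ for $j\ge1$, and sends everything else into $\Lambda$. Suppose that nontrivial pictures exist, and choose one with $h$ minimal, over all $i$.

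Every loop $\varphi|_{\partial\Delta_j}$ is essential in $Y_{i(j)}$. Otherwise, if $j\ge1$, we could erase $\Delta_j$, because $\pi_2(E_{i(j)})=0$. If $j=0$, filling the loop in $Y_i$ would give an essential sphere in $E$, so $h\ge1$. Removing $\Delta_1$ from this sphere gives a smaller picture, which is trivial. The sphere would then be homotopic into $E_{i(1)}$, which is absurd.

We may thus assume that these loops are cyclically reduced, of length at least $6L$. Outside the discs, make $\varphi$ transverse to the midpoints of the edges of $\Lambda$. The arcs in the preimage of the midpoints form a graph on $S^2$. Its vertices are the discs, and each has valence at least $6L$. An arc with both ends on one disc cuts off two reduced, hence essential, loops of $\Lambda$, so it has other discs on both sides.

Choose a component of this graph with a face that contains all the other components, and call that face exceptional. Let $v$ be the number of vertices of the component. No other face is a monogon. Merge the two sides of every nonexceptional bigon. By Euler's formula fewer than $3v$ edges remain, whereas there were at least $3Lv$. Hence there are $L+1$ consecutive parallel arcs, joining say $\Delta_j$ to $\Delta_k$. They correspond to $L+1$ distinct edges of $Y_{i(j)}\cap Y_{i(k)}$, so $i(j)=i(k)$.

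Thicken one of these arcs to a band on which $\varphi$ is constant. If $j\ne k$, then $\Delta_j$, $\Delta_k$ and the band merge into one disc. If $j=k$, then $\Delta_j$ and the band form an annulus. One of its complementary discs misses $\inte\Delta_0$ and contains at least one, but fewer than $h$, of the other discs. By minimality it can be pushed into $E_{i(j)}$ relative to its boundary, and absorbed into $\Delta_j$. In both cases we get a nontrivial picture with smaller $h$, a contradiction.
\end{proof}

\subsection*{An infinite complex}
For every $L\ge1$ choose a connected finite covering $Y_L\to R$ of girth at least $6L$, a prime $q$, and an injection $\xi$ of the edge set of $Y_L$ into $\mathbb F_q$. These exist by residual finiteness, and we choose them by an algorithmic search. Let $\Lambda_L$ be obtained from $Y_L$ by replacing each edge $e$ with $q$ parallel edges $(e,a)$, $a\in\mathbb F_q$.

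For $\eps\in\{0,1\}$ let $\cP_{L,\eps}\subset\mathbb F_q[t]$ be the set of polynomials $\eps t^L+(\text{terms of degree}<L)$. Every such polynomial $f$ defines an embedding
$$\varphi_f\colon Y_L\to\Lambda_L,\qquad e\mapsto\big(e,f(\xi(e))\big).$$
We use the two basic properties of Reed--Solomon codes:
\begin{itemize}
\item[(a)] two distinct elements of $\cP_{L,0}\cup\cP_{L,1}$ agree in at most $L$ points;
\item[(b)] for either $\eps$, the values of a random $f\in\cP_{L,\eps}$ at $L$ or fewer distinct points are independent and uniformly distributed.
\end{itemize}
Form $X_\infty$ from $R_0\sqcup R_1\sqcup\bigsqcup_L\Lambda_L$ by attaching a cylinder $Y_L\times[0,1]$ for every $L$, $\eps$ and $f\in\cP_{L,\eps}$. One end is attached by $\varphi_f$, and the other by the covering $\psi_\eps\colon Y_L\to R_\eps$.

\begin{prop}\label{infinite}
The complex $X_\infty$ satisfies (1) and (2) of Theorem~\ref{smear}.
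\end{prop}

\begin{proof}
(1) Let $k\ge1$. Represent a class by a bounded invariant cocycle $c$ on $(k+1)$-tuples of vertices of $\wt X_\infty$. Identify $F=\pi_1(R)$ with the vertex set of the tree $\wt R$. Given a cellular map $\varphi\colon Y_L\to X_\infty$ and a vertex $y$ of $Y_L$, let $\varphi_y\colon\wt R\to\wt X_\infty$ be a lift of the composition of $\varphi$ with the covering $(\wt R,1)\to(Y_L,y)$ over $R$. Let $c_\varphi$ be the average over $y$ of the cocycles $\varphi_y^*c$ on $F^{k+1}$. Translation by an element of $F$ permutes these cocycles, so $c_\varphi$ is $F$-invariant. The cocycle $c_\eps:=c_{\psi_\eps}$ does not depend on $L$, and it represents $i_\eps^*[c]$.

Suppose that $\varphi$ and $\psi$ are homotopic, and choose the lifts $\varphi_y,\psi_y$ at the two ends of a lifted homotopy. Then $c_\psi-c_\varphi=\delta b$, where $b(\gamma_0,\dots,\gamma_{k-1})$ is the average over $y$ of
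\begin{equation}\label{prism}
\sum_{j=0}^{k-1}(-1)^j\,c(\varphi_y\gamma_0,\dots,\varphi_y\gamma_j,\psi_y\gamma_j,\dots,\psi_y\gamma_{k-1}).
\end{equation}
The cochain $b$ is $F$-invariant, and $\|b\|_\infty\le k\|c\|_\infty$. This applies to $\varphi_f$ and $\psi_\eps$ for every $f\in\cP_{L,\eps}$.

Consider a tuple in $F^{k+1}$ which spans a subtree with at most $L$ edges. For fixed $y$, the value of $(\varphi_f)_y^*c$ on it is a function of the values of $f$ at $L$ or fewer given points. By (b), the averages of $c_{\varphi_f}$ over $\cP_{L,0}$ and over $\cP_{L,1}$ agree on the tuple. Hence there is an invariant cochain $b_L$, with $\|b_L\|_\infty\le2k\|c\|_\infty$, such that $c_0-c_1=\delta b_L$ on all these tuples. A pointwise limit of a subsequence of the $b_L$ is a bounded invariant primitive of $c_0-c_1$.

(2) For $f\in\cP_{L,0}$ let $E_f$ be the covering of $C$ associated with the image of $\pi_1(Y_L)$. For $f\in\cP_{L,1}$ let $E_f$ be the covering $Y_L$ of $R_1$. The lift $Y_L\to E_f$ is $\pi_1$-surjective, so its mapping cylinder is homotopy equivalent, relative to $Y_L$, to a complex with $1$-skeleton $Y_L$. Attach these mapping cylinders to $\Lambda_L$ along the maps $\varphi_f$. By (a) and Lemma~\ref{sc}, the result $E^L$ is aspherical and the $E_f$ are incompressible in it. Now $C\cup_{R_0}X_\infty$ is homotopy equivalent to a graph of spaces with vertex spaces $C$, $R_1$, $E^1,E^2,\dots$ and edge spaces $E_f$. Whitehead's theorem applies.
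\end{proof}

\subsection*{Passing to a finite complex}
We call a countable complex \emph{enumerable} if an algorithm lists its cells and their combinatorial attaching maps.

\begin{lem}\label{embed}
Every enumerable aspherical complex of dimension $d\le2$ has a $\pi_1$-injective map to a finite connected aspherical complex of dimension at most $d$. For $d\le1$ the map can be chosen computable.
\end{lem}

\begin{proof}
Identify all vertices. Up to homotopy, this gives the wedge of the components with some circles. We obtain an aspherical presentation $G=\langle g_1,g_2,\dots\mid r_1,r_2,\dots\rangle$. If $d=0$ we are done. If $d=1$, send $g_i$ to $b^{-i}ab^i$ in the free group $\langle a,b\rangle$.

If $d=2$, follow Higman, Neumann and Neumann and form the HNN extension of $G*\langle a,b\rangle$ which conjugates $b^{-i}ab^i$ to $g_ia^{-i}ba^i$ for every $i$. Both families are free bases of the subgroups that they generate, so the new presentation is aspherical. Eliminating the $g_i$ does not change its homotopy type, and leaves three generators. Finally, add a generator $z$ and the relator $z$, and multiply the $j$th old relator by $z^j$. This again preserves the homotopy type, and it makes the set of relators recursive. Now apply Theorem~\ref{Sapir}.
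\end{proof}

We cannot apply this lemma to the whole of $X_\infty$, which need not be incompressible in $C\cup_{R_0}X_\infty$. We apply it to small pieces.

\begin{proof}[Proof of Theorem~\ref{smear}]
There is a natural map $\pi\colon X_\infty\to R\times[0,2]$ which sends $R_0$, the graphs $\Lambda_L$ and $R_1$ to the levels $0$, $1$ and $2$. It is a homeomorphism from each open cell to an open cell. So there are a finite triangulation $K$ of $R\times[0,2]$ and an enumerable triangulation of $X_\infty$ for which $\pi$ is simplicial and injective on simplices. For a simplex $\sigma$ of $K$, let $D(\sigma)$ be its closed dual block and put $P_\sigma=\pi^{-1}(D(\sigma))$. The components of $P_\sigma$ are dual blocks of $X_\infty$, hence contractible. If $\tau$ is a face of $\sigma$, then $P_\sigma\subset P_\tau$.

We treat the simplices $\sigma$ one at a time, in order of decreasing dimension. At the step $\sigma$, we take the map $P_\sigma\to J_\sigma$ given by Lemma~\ref{embed} and attach its mapping cylinder along $P_\sigma$. We then add this cylinder to $P_\tau$ for every face $\tau$ of $\sigma$, including $\sigma$ itself. Just before this step, $P_\sigma$ is enumerable and has dimension at most $2-\dim\sigma$.

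Fix $C$ as in (2), and let $B$ be the union of $C$ and the complex built so far. We claim that at every stage $B$ is aspherical, and that $R_1$ and all the $P_\tau$ are incompressible in $B$. In particular, Lemma~\ref{embed} does apply at each step. Initially the claim holds by Proposition~\ref{infinite}. Consider the step $\sigma$, and denote the enlarged spaces by primes. By Whitehead's theorem, $B'$ is aspherical and $B$ is incompressible in it. This deals with $R_1$ and with the unchanged $P_\tau$. If $\tau$ is a face of $\sigma$, then $P_\sigma$ is incompressible in $P_\tau$, so $P'_\tau$ is aspherical and $P_\tau$ is incompressible in it. Since $B'=B\cup_{P_\tau}P'_\tau$, the space $P'_\tau$ is incompressible in $B'$. This proves the claim.

The final complex $X^+$ does not depend on $C$. It satisfies (2) by the claim, and it satisfies (1) because it contains $X_\infty$. The blocks $D(\sigma)$ are contractible, so $\pi$ extends step by step to $X^+$, with $\pi(P_\sigma)\subset D(\sigma)$. Projecting to $R$ gives $\rho$.

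At the end we have $P_\sigma\simeq J_\sigma$ for every $\sigma$. Thus $P_\sigma$ is contractible for triangles, and is a finite graph up to homotopy for edges. Any union of the $P_\sigma$ over a set of edges is therefore a finite graph up to homotopy. The complex $X^+$ is obtained from the union over all edges by attaching the finitely many spaces $P_v\simeq J_v$, $v$ a vertex, along such unions. Hence it is homotopy equivalent to a finite $2$-complex. Attach to this complex the mapping cylinders of the maps induced by $i_0$ and $i_1$. The result $X$ is homotopy equivalent to $X^+$ relative to $R_0\sqcup R_1$.
\end{proof}

From now on we assume, as we may, that $X$ is a polyhedron and that $R_0=R_0\times\{0\}$ has a collar neighbourhood $R_0\times[0,1]$ disjoint from $R_1$.

\section{Construction of the manifold $W$}\label{s:W}

\subsection*{Mirrors pulled back along a simplicial map}
Let $p\colon A\to K$ be a surjective simplicial map of finite complexes with connected fibres. Over each open simplex $p$ is a product. Inside a simplex of $A$, a point can be written as $\sum_u\lambda_ua_u$, where $u$ runs over vertices of $K$ and $p(a_u)=u$. By moving the coefficients linearly, we lift to $A$ the radial contraction of the open star of any simplex of $K$ to its barycentre.

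Let $\wt A\to A$ be a regular covering, possibly disconnected, with group $\Gamma$. By the previous paragraph, the components of the fibres of $\wt A\to K$ are the points of a cell complex $\wt K$. Its closed cells map homeomorphically onto simplices of $K$, and $\wt K/\Gamma=K$. We call $\wt p\colon\wt A\to\wt K$ the \textbf{unfolding} of $p$. The barycentric subdivision $\wt K'$ is the order complex of a poset, hence a flag complex.

Let $\lambda_v$ be the barycentric coordinates of the barycentric subdivision $K'$. For the vertices $v$ of $K'$ we consider one of two families of sets:
$$D(v)=\{\lambda_v\ge\lambda_u\text{ for all }u\},\qquad\text{or, if }\dim K\le2,\qquad D(v)=\{\lambda_v\ge1/4\}.$$
The sets $A_v=p^{-1}(D(v))$ are the \textbf{mirrors}.

\begin{dfn}
Let $B$ be a compact connected polyhedron containing $A$, and let $\cV$ be a set of vertices of $K'$. The \textbf{reflection space} of $B$ is the quotient of $(\Z/2)^{\cV}\times B$ by the relations $(w,b)\sim(w+e_v,b)$ for $v\in\cV$ and $b\in A_v$. The \textbf{circle space} of $B$ is
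$$\{(b,\theta)\in B\times(S^1)^{\cV}:\ \theta_v=0\text{ unless }b\in A_v\}.$$
\end{dfn}

\begin{lem}\label{mirror}
Suppose that $B$ is aspherical and that the fibres of $p$ are incompressible in $B$. Let $E\subset B$ be an incompressible subpolyhedron such that $E\cap A$ is the preimage of a subcomplex of $K$. Then the reflection space and the circle space are aspherical, and in each of them the part lying over $E$ is incompressible.
\end{lem}

\begin{proof}
Let $\wt A$ be the preimage of $A$ in the universal covering $\wt B$. The unfolding $\wt p$ has contractible fibres. The lifts of the mirrors are the sets $\wt A_v=\wt p^{\,-1}(D(v))$, where now $v$ is a vertex of $\wt K'$. For a set $\sigma$ of such vertices put $\wt A_\sigma=\bigcap_{v\in\sigma}\wt A_v$, with $\wt A_\emptyset=\wt B$. If $\sigma\neq\emptyset$ is not a simplex, then $\wt A_\sigma$ is empty. If it is a simplex, then $\bigcap_{v\in\sigma}D(v)$ lies in its open star and is star-shaped about its barycentre. Since $p$ is also simplicial from a derived subdivision of $A$ to $K'$, the set $\wt A_\sigma$ deformation retracts onto a fibre of $\wt p$. So it is contractible.

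A component $\wt E$ of the preimage of $E$ is contractible, and it meets $\wt A$ in the preimage of a subcomplex of $\wt K$. The subdivision of this subcomplex is full in $\wt K'$. As before, $\wt E\cap\wt A_\sigma$ is contractible if $\sigma$ belongs to it, and empty otherwise. Let $\mathcal L$ be the full subcomplex of $\wt K'$ on the vertices over $\cV$, and let $\mathcal L_E\subset\mathcal L$ be the full subcomplex determined by $\wt E$. Both are flag.

The reflection space is covered by Davis' basic construction for $\wt B$ and the right-angled Coxeter group with nerve $\mathcal L$. The basic construction is contractible whenever the chamber and all the intersections of mirrors indexed by simplices of the nerve are contractible~\cite[Chapters 8, 9 and 11]{D2}. This is the case here. Each component of the part over $E$ is covered by a subspace of it, namely by the basic construction for some $\wt E$ and $\mathcal L_E$, which is contractible too.

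The covering of the circle space induced by $\wt B\to B$ is $\bigcup_{\sigma}\wt A_\sigma\times(S^1)^\sigma$, where $\sigma$ is empty or a simplex of $\mathcal L$. It projects to the Salvetti complex $\bigcup_\sigma(S^1)^\sigma$ of $\mathcal L$. Over each open cell this projection is a product with contractible fibre, so it is a homotopy equivalence. In the same way, the part over $\wt E$ is equivalent to the Salvetti complex of $\mathcal L_E$. The Salvetti complex of a flag complex is nonpositively curved, and it retracts onto that of any full subcomplex~\cite{CD}. The conclusion follows.
\end{proof}

\subsection*{The ambient manifold}
Let $\An=D^2\setminus\inte D_0$ be an annulus, where $D_0$ is a smaller disc, and identify $\partial D_0$ with $S^1$. Fix a PL map $\kappa\colon\An\to D^2$ which collapses $\partial D_0$ to the centre and is the identity on $\partial D^2$. We ask that all the other fibres be points or arcs, and that they be points over $\partial D^2$ and along some radius. A simplicial map from an annulus, bounded by a triangle and a hexagon, to the cone on the hexagon will do.

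Let $S_0$ be a one-holed torus, and let $S=S_0\cup(S^1\times[0,\infty))$ be obtained by adding a cusp. Let $\ov S_0$ be the closed torus obtained by capping off $S_0$, and let $\ov S=\ov S_0\cup[0,\infty)$, with the ray attached at the centre of the cap. Define $s\colon S\to\ov S$ to be $\kappa$ on a collar of $\partial S_0$ in $S_0$, the identity on the rest of $S_0$, and the projection on the cusp. Let $\Theta\subset S$ consist of a spine of $S_0$ disjoint from the collar, the ray $\{0\}\times[0,\infty)$, and an arc joining them along the chosen radius. Then $s$ is injective on $\Theta$, and $s^{-1}(s(x))=\{x\}$ for the points $x\in\Theta$ off the ray.

Fix $n\ge15$ and a closed connected oriented hyperbolic manifold $Q$ of dimension $n-10\ge5$. Put
$$V=Q\times S^5,\qquad C=Q\times S_0^5,\qquad\ov V=Q\times\ov S^{\,5},\qquad\ov C=Q\times\ov S_0^{\,5},$$
where the exponents denote Cartesian powers. We call $C$ the \textbf{core}. On $V$ and $\ov V$, let $y_j\ge0$ be the height in the $j$th cusp or ray, extended by zero. Note that
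\begin{equation}\label{dim}
\ov C\text{ is a closed oriented $n$-manifold, and }\dim(\ov V\setminus\ov C)=n-1 .
\end{equation}

\subsection*{Attaching the smearing complex}
Choose a rose $R$ and a $\pi_1$-surjective map $r\colon R\to C$. Let $X$ be given by Theorem~\ref{smear}. We first cover $X$ by the interiors of five subpolyhedra $U_1,\dots,U_5$ with contractible components.

Cover $R_0$ by the interiors of two compact forests, and let $U_4,U_5\subset R_0\times[0,1]$ be their products with $[0,1/2]$. Put
$$X^\flat=\{(x,\theta_4,\theta_5)\in X\times(S^1)^2:\ \theta_j=0\text{ unless }x\in U_j\}.$$
Triangulate so that $X^\flat\to X$ is simplicial and $R_0,R_1,U_4,U_5$ are subcomplexes. Let $\cV_X$ be the set of vertices of the barycentric subdivision of $X$ which are not in $R_0$. For $j=1,2,3$, let $U_j$ be the union of the sets $\{\lambda_v\ge1/4\}$ over those $v\in\cV_X$ which are barycentres of $(j-1)$-simplices. This is a disjoint union of contractible sets, and it misses $R_0$. The interiors of $U_1,U_2,U_3$ cover the complement of $R_0\times[0,1/2)$, and those of $U_4,U_5$ cover the rest. Put
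$$X^\natural=\{(x,\theta)\in X\times(S^1)^5:\ \theta_j=0\text{ unless }x\in U_j\},$$
so that $X\subset X^\flat\subset X^\natural$. Let $R_\eps^\natural$ be the part of $X^\natural$ over $R_\eps$.

We now choose a PL map $g=(g_Q,g_1,\dots,g_5)\colon X\to V$ homotopic to $r\circ\rho$. The $Q$-component of $r$ is homotopic to an embedding. A regular neighbourhood of its image is an orientable handlebody, so it is a smooth product $\Hb\times D^2$, where $\Hb$ is a handlebody with spine $R$. Fix $d\in\partial D^2$. Since $\dim X=2$ and $\dim Q\ge5$, general position lets us take $g_Q$ to be an embedding which sends $R_1$ onto $R\times\{d\}$ and sends $X\setminus R_1$ outside $\Hb\times D^2$.

Next, choose PL functions $h_j\colon X\to[0,\infty)$, supported in the interior of $U_j$, such that $\max_jh_j$ vanishes exactly on $R_0$ and exceeds $1$ on $R_1$. Since $U_j$ has contractible components, the $j$th surface component of $r\circ\rho$ is homotopic to a map to the spine which sends a neighbourhood of $U_j$ to the foot of the arc of $\Theta$. Pushing along this arc, we get a map $g_j\colon X\to\Theta$ such that the preimage of the ray is exactly $U_j$, and whose height is $h_j$.

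Rotating the $j$th cusp by $\theta_j$ extends $g$ to an embedding $X^\natural\subset V$. By construction, $X^\natural$ is the full preimage of its image $\ov X\subset\ov V$, and $X^\natural\cap C=R_0^\natural$. Moreover $R_0\to C$ is $\pi_1$-surjective.

\begin{lem}\label{spine}
The space $C\cup X^\natural$ is aspherical, and $R_1^\natural$ is incompressible in it.
\end{lem}

\begin{proof}
The space $B=C\cup X^\flat$ is obtained from $C\cup_{R_0}X$ by attaching $R_0^\natural\times[0,1/2]$ along its deformation retract $(R_0^\natural\times\{0\})\cup(R_0\times[0,1/2])$. By Theorem~\ref{smear}, it is aspherical and $R_1$ is incompressible in it. The fibres of $X^\flat\to X$ are products of cusp circles from distinct factors. They are $\pi_1$-injective in $V$, hence in $B$. Finally, $C\cup X^\natural$ is the circle space of $B$ for the map $X^\flat\to X$, the set $\cV_X$ and the second family of mirrors. Apply Lemma~\ref{mirror} with $E=R_1$.
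\end{proof}

\subsection*{Thickening and reflecting}
To create the boundary $Z\times S^1$, we drill a tube along $R_1$. Let
$$\Omega=\inte\Hb\times\{\max\nolimits_jy_j>1\}\subset\Hb\times S^5,$$
and let $\ov\Omega$ be its image in $\Hb\times\ov S^{\,5}$, which has dimension $n-3$. We regard $\Omega\times D^2$ as a tube in $V$, and $\ov\Omega\times D^2$ as a tube in $\ov V$. Delete from $V$ and from $\ov V$ the points which lie in the closure of the tube but not in the tube. Delete also $\Omega\times\inte D_0$ from $V$. We obtain a manifold $V'$ with boundary $\Omega\times S^1$, and an open subset $\ov V'$ of $\ov V$.

Let $\chi\colon V'\to V$ be $\id\times\kappa$ on $\Omega\times\An$ and the identity elsewhere. Composing $\chi$ with $V\to\ov V$ gives a proper surjective PL map
$$p\colon V'\to\ov V'.$$
Each fibre of $p$ is a product of points, arcs and circles.

The space $C\cup X^\natural$ lies in $V'$ and meets the tube exactly in $R_1^\natural\subset\Omega\times\{d\}$. We also view $R_1^\natural$ as a subset of $\Omega$, with image $\ov R_1\subset\ov\Omega$. The compact polyhedron $\ov G=\ov C\cup\ov X\cup(\ov R_1\times D^2)$ has preimage
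$$G=(C\cup X^\natural)\cup_{R_1^\natural}(R_1^\natural\times\An).$$
By Lemma~\ref{spine} and Whitehead's theorem, $G$ is aspherical, and $G\cap\partial V'=R_1^\natural\times S^1$ is incompressible in it.

Triangulate so that $p$ is simplicial and $\ov G$ is a full subcomplex. Let $\mu\colon\ov V'\to[0,1]$ be the simplicial function which is $1$ at the vertices of $\ov G$ and $0$ at the others. Put
$$\ov N=\{\mu\ge1/2\},\qquad\ov A=\{\mu=1/2\},\qquad N=p^{-1}(\ov N),\qquad A=p^{-1}(\ov A).$$
Then $N$ is a regular neighbourhood of $G$ in $V'$. Its boundary is $A\cup E$, where $E=N\cap\partial V'$ is a regular neighbourhood of $R_1^\natural\times S^1$ in $\partial V'$. So $N$ is a compact aspherical $n$-manifold, and $E$ is incompressible in it. Since $p$ collapses the circles of $\partial V'=\Omega\times S^1$, we have $E=Z_0\times S^1$ for a compact manifold $Z_0\subset\Omega$.

The fibres of $p$ in $N$ are incompressible. Indeed, a fibre outside $E$ is, up to homotopy, a product of cusp circles from distinct factors, so it is $\pi_1$-injective even in $V$. A fibre in $E$ is the product of such a space with the factor $S^1$, so it is $\pi_1$-injective in $E$.

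Triangulate $p\colon A\to\ov A$ so that $p(A\cap E)$ is a subcomplex and the $y_j$ are linear on simplices. Let $\cV$ be the set of all vertices of the barycentric subdivision of $\ov A$, and use the first family of mirrors. \emph{We define $W$ to be the reflection space of $N$.}

The mirrors cover $A$. Suppose that $a\in A$ lies in exactly the mirrors $A_{v_0},\dots,A_{v_k}$. The functions $(\lambda_{v_i}-\lambda_{v_0})\circ p$, $1\le i\le k$, are linear and independent along the open simplex containing $a$, in a derived subdivision of $A$. So they are part of a PL chart of $A$ at $a$, compatible with $\partial A$ (compare~\cite{Co}). Hence the mirrors and $E$ meet like the faces of an orthant, and $W$ is a compact connected PL manifold. We orient it by giving the chamber $\{w\}\times N$ the sign $(-1)^{|w|}$, where $|w|$ is the sum of the coordinates of $w$.

The mirrors meet $E$ in unions of circles $\{z\}\times S^1$. Thus $\partial W=Z\times S^1$, where the closed, possibly disconnected manifold $Z$ is the union of the chambers $\{w\}\times Z_0$. By Lemma~\ref{mirror}, $W$ is aspherical and $\partial W$ is incompressible. By Whitehead's theorem, every $M(\Sigma)$ is aspherical.

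We also check that $M(\Sigma)$ is smoothable. Smoothability of PL manifolds passes to boundaries, to products with $[0,1]$ and to codimension zero submanifolds~\cite{HM}. The union of $Z_0\times\Sigma$ with copies of $N$ is a codimension zero submanifold of the smooth manifold formed by $\Omega\times\Sigma$ and copies of $V'$. The manifold $M(\Sigma)$ is obtained from this union by doubling along one mirror at a time. Finally, the double of a manifold $Y$ along a codimension zero submanifold of $\partial Y$ embeds with codimension zero in $\partial(Y\times[0,1])$.

\section{The simplicial volume of $M(\Sigma)$}\label{s:vol}

In this section we complete the proof of Theorem~\ref{signs}. Write $M=M(\Sigma)$. For $w\in(\Z/2)^{\cV}$, let $C_{w,i}$ be the core of the chamber $w$ in the $i$th copy of $W$. These cores are pairwise disjoint, and $C_{w,i}$ has sign $(-1)^{|w|}\eps_i$.

\subsection*{Collapsing the tori}
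The following is a form of Gromov's vanishing theorem~\cite{G,I}. We include the proof because we need its naturality.

\begin{lem}\label{amen}
Let $P\colon M\to\ov M$ be a surjective simplicial map of finite connected complexes, whose fibres are connected and have amenable fundamental groups. Every $\beta\in H_b^k(M)$ determines a class $\ov\beta\in H^k(\ov M)$ such that $P^*\ov\beta$ is the image of $\beta$ in $H^k(M)$. If $\ov C\subset\ov M$ is a connected subcomplex with preimage $C$, then $\ov\beta|_{\ov C}$ is the class determined by $\beta|_C\in H_b^k(C)$.
\end{lem}

\begin{proof}
Let $\Gamma=\pi_1(M)$, and represent $\beta$ by a bounded invariant cocycle $c$ on $\Gamma^{k+1}$. Let $\wt M\to\wt K$ be the unfolding of $P$. The vertices of $\wt K$ have amenable stabilizers, so there is an equivariant family of means $m_v$ on $\Gamma$ indexed by them. The formula
$$c_m(v_0,\dots,v_k)=\int\!\cdots\!\int c(\gamma_0,\dots,\gamma_k)\,dm_{v_k}(\gamma_k)\cdots dm_{v_0}(\gamma_0)$$
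defines an invariant cocycle. It descends to a cocycle on the ordered simplicial chains of $\ov M$, and we let $\ov\beta$ be its class.

For any two equivariant families of means, the analogue of~\eqref{prism} is an invariant primitive of the difference of the two cocycles. In particular $\ov\beta$ is well defined. On the vertices of $\wt M$, compare the family pulled back from $\wt K$ with a family of Dirac masses. This identifies $P^*\ov\beta$. For the last statement, the unfolding of $C\to\ov C$ maps $\pi_1(C)$-equivariantly to $\wt K$. On its vertices, compare the family pulled back from $\wt K$ with the push-forward to $\Gamma$ of an equivariant family of means on $\pi_1(C)$.
\end{proof}

Let $\ov W$ be the reflection space of $\ov N$ along the sets $D(v)$. The map $p$ induces a map $W\to\ov W$. Let $\ov Z$ be the image of $\partial W$, which has dimension at most $n-3$. Let $\ov\Sigma$ be the capped-off surface, and let $\Sigma\to\ov\Sigma$ be given by $\kappa$ near each boundary circle. Form $\ov M$ by attaching a copy of $\ov W$ to $\ov Z\times\ov\Sigma$ over the centre of each cap. We obtain a PL map $P\colon M\to\ov M$ whose fibres are products of points, arcs and circles.

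Each $C_{w,i}$ is the preimage of a copy $\ov C_{w,i}$ of $\ov C$. By~\eqref{dim}, the complement of these copies in $\ov M$ has dimension less than $n$. Moreover, $C\to\ov C$ is a homeomorphism over a nonempty open set. Therefore
\begin{equation}\label{push}
P_*[M]=\sum_{w,i}(-1)^{|w|}\eps_i\,[\ov C_{w,i}] .
\end{equation}

\subsection*{Vanishing}
Let $\beta\in H_b^n(M)$ and fix $w$. The chamber $w$ of the $i$th copy of $W$ contains a copy of $X$. Its rose $R_1$ can be moved across $R_1\times\An$ and then along $\Sigma$, until it becomes $R_1\times\{x\}\subset(\{w\}\times Z_0)\times\Sigma$ for a fixed point $x\in\Sigma$. So the restriction of $\beta$ to this rose does not depend on $i$. By Theorem~\ref{smear}(1), neither does its restriction to $R_0\subset C_{w,i}$.

Since $R_0\to C$ is $\pi_1$-surjective, Theorem~\ref{MZ} shows that $\beta|_{C_{w,i}}\in H_b^n(C)$ does not depend on $i$. By Lemma~\ref{amen}, the number $a_w=\langle\ov\beta,[\ov C_{w,i}]\rangle$ does not depend on $i$ either. Now~\eqref{push} gives
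$$\langle\beta,[M]\rangle=\langle\ov\beta,P_*[M]\rangle=\Big(\sum_i\eps_i\Big)\Big(\sum_w(-1)^{|w|}a_w\Big).$$
If $\sum_i\eps_i=0$, then every bounded class vanishes on $[M]$, so $\|M\|=0$.

\subsection*{Positivity}
Reflecting $C=Q\times S_0^5$ in its five faces gives a closed manifold $\widehat C$, with chambers indexed by $(\Z/2)^5$. It is the product of $Q$ and five surfaces of genus two, so $\|\widehat C\|>0$. Let $u\colon N\to C$ be the composition of $\chi$ with the retraction that collapses each cusp onto its boundary circle. It is the identity on $C$, and it sends $N\setminus C$ into $\partial C$.

Since $\ov A$ misses $\ov C$, for every $v\in\cV$ there is an index $j(v)$ with $y_{j(v)}(v)>0$. The function $y_{j(v)}$ is nonnegative and linear on simplices, so it is positive on $D(v)$. Hence $u$ sends the mirror $A_v$ into the face $j(v)$ of $C$. Let $\phi\colon(\Z/2)^{\cV}\to(\Z/2)^5$ be the homomorphism $e_v\mapsto e_{j(v)}$. Then $(w,x)\mapsto(\phi(w),u(x))$ defines a map $W\to\widehat C$. On $\partial W=Z\times S^1$ it factors through $Z$. So it extends over $Z\times\Sigma$, and we get a map $M\to\widehat C$.

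An interior point of the chamber $0$ of $\widehat C$ has exactly one preimage in each $C_{w,i}$ with $w\in\ker\phi$, and no other preimages. The elements of $\ker\phi$ have $|w|$ even. Thus the degree is $|\ker\phi|\cdot\sum_i\eps_i$. If $\sum_i\eps_i\ne0$, it follows that $\|M\|>0$. This proves Theorem~\ref{signs}.\qed

\section{Proof of the main theorem}\label{s:bilip}

Let $\Sigma_0$ be a four-holed sphere with signs $+,-,+,-$, and let $\Sigma_1$ be a three-holed sphere with signs $+,-,+$. Put $M_k=M(\Sigma_k)$. By Theorem~\ref{signs} we have $\|M_0\|=0<\|M_1\|$. It remains to compare the universal coverings.

\subsection*{Bi-Lipschitz maps between signed surfaces}
Give $\Sigma_0$ and $\Sigma_1$ hyperbolic metrics for which the boundary parametrizations are geodesics of constant speed. Then $\wt\Sigma_k$ is a convex subset of the hyperbolic plane. Each of its boundary lines has a sign and a covering map to $S^1$. The preimages of $0\in S^1$ are called \textbf{marked points}.

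The next lemma is a variant of the results on fattened trees in~\cite[Section 1]{BN}; see also~\cite{CM}. We need exact control on every boundary line, so we give a direct proof.

\begin{lem}\label{surface}
Let $x_0\in\wt\Sigma_0$ and $x_1\in\wt\Sigma_1$ be marked points of the same sign. There is a bi-Lipschitz homeomorphism $\wt\Sigma_0\to\wt\Sigma_1$ which sends $x_0$ to $x_1$, preserves signs, and commutes with the maps $\partial\wt\Sigma_k\to S^1$. Its constant does not depend on $x_0$ and $x_1$.
\end{lem}

\begin{proof}
Cut $\Sigma_0$ along four, and $\Sigma_1$ along two, disjoint geodesic arcs orthogonal to the boundary, each joining components of opposite signs, so that the pieces are octagons. Call the lifts of the arcs \emph{seams} and the lifts of the octagons \emph{tiles}. Let $\lambda$ bound the lengths of all boundary circles. Choose $J$ so that $J$ turns around any boundary circle have length greater than $4\lambda$.

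An ordered pair $(x,y)$ of marked points is \emph{short} if $x$ and $y$ lie on the two lines joined by some seam $\alpha$, each within $4\lambda$ of the endpoint of $\alpha$ on its line. We orient the lines as the boundary of $\wt\Sigma_k$. The \emph{region beyond} $(x,y)$ is the side of the segment $[x,y]$ that contains the positive ray from $x$ and the negative ray from $y$. Let $x^+$ and $y^-$ be the $J$th marked points along these rays. Both lie past $\alpha$.

Let $T$ be the union of the tiles that run along the two boundary segments from $\alpha$ to $x^+$ and from $\alpha$ to $y^-$. These two rows share only their first tile. At the seam opposite to $\alpha$ in that tile, add to $T$ a row of $m\ge0$ further tiles, each attached at the seam opposite to the previous one. Going around $\partial T$ from $x^+$ to $y^-$, we meet distinct lines $\ell_0,\dots,\ell_l$, and consecutive lines are joined by seams. Each intermediate line $\ell_i$ contains at most three sides of tiles of $T$. Choose on it a marked point $z_i$ within $\lambda$ of these sides, and put $z_0=x^+$, $z_l=y^-$. Then all the pairs $(z_i,z_{i+1})$ are short. The region beyond $(x,y)$ is the union of the convex polygon with vertices $x,z_0,\dots,z_l,y$ and the regions beyond these pairs.

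The signs of the $\ell_i$ alternate, so $l$ is odd. Increasing $m$ by one increases $l$ by two. Hence, given a short pair in $\wt\Sigma_0$ and one in $\wt\Sigma_1$ with the same signs, we can make $l$ the same for both, with $m$ uniformly bounded. Map one polygon onto the other by a bi-Lipschitz homeomorphism which matches the vertices and has constant speed on each side. On the sides $[x,x^+]$ and $[y^-,y]$ it commutes with the maps to $S^1$. The new short pairs again have the same signs, so we can iterate.

Begin with short pairs $(x_0,y_0)$ and $(x_1,y_1)$, and with their reverses. The polygons obtained have disjoint interiors, bounded diameter, and marked points as vertices. So they form a locally finite family, with closed union. The union is also open, because every interior side has polygons on both sides, and every vertex is the endpoint of two boundary sides. Thus the polygons tile $\wt\Sigma_k$. Up to deck transformations there are only finitely many polygons of this kind, so the maps between them can be chosen uniformly bi-Lipschitz. They fit together to give the required homeomorphism.
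\end{proof}

\subsection*{The conclusion of the proof}
Since $\partial W$ is incompressible, $\wt M_k$ is a tree of spaces. Its vertex spaces are of two kinds: copies of $\wt W$, each with a sign, and copies of $\wt Z'\times\wt\Sigma_k$, where $Z'$ is a component of $Z$. A copy of $\wt W$ is attached only along lines of its own sign.

We build a homeomorphism $\wt M_0\to\wt M_1$ by moving outwards in the tree. Start with a lift of $\id_W$ between two positive copies of $\wt W$. Suppose that the map is defined on some copy of $\wt W$, where it is a lift of $\id_W$ onto a copy of the same sign. On a boundary component $\wt Z'\times\R$, it is the product of a deck transformation of $\wt Z'$ and a map of lines that commutes with the maps to $S^1$. By Lemma~\ref{surface}, it extends as a product to a homeomorphism $\wt Z'\times\wt\Sigma_0\to\wt Z'\times\wt\Sigma_1$ between the adjacent vertex spaces. On each of the other boundary components, this extension preserves the sign and lifts the identity of $Z'\times S^1$. It therefore extends to a lift of $\id_W$ between the next copies of $\wt W$, and we continue.

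At every vertex space the map induces a bijection of boundary components, so the result is a homeomorphism. Fix a PL metric on $W$, and use product metrics on $Z\times\Sigma_k$. The resulting length metric on the compact manifold $M_k$ is bi-Lipschitz equivalent to any Riemannian metric on a smoothing. Our homeomorphism is uniformly bi-Lipschitz on the vertex spaces, which form a locally finite closed cover. So it changes the length of every path by a bounded factor, and it is bi-Lipschitz. By the \v Svarc--Milnor lemma, $\pi_1(M_0)$ and $\pi_1(M_1)$ are quasi-isometric. This proves Theorem~\ref{main}.\qed

\end{document}
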